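# Ruelle's susceptibility function: continuation for finite critical orbits, natural boundary for infinite ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruelle proved that, for certain analytic Markov interval maps, the susceptibility function is meromorphic in $\mathbb C$ with no pole at $1$. We extend this to all smooth postcritically finite maps with nonflat critical points and repelling cycles, on a topologically exact cycle of intervals. We then prove a converse for unimodal maps with a nondegenerate critical point whose critical value has a positive Lyapunov exponent $\chi$: the conclusion holds only if the critical orbit is finite. For almost every non-regular quadratic map, every nonzero perturbation and every observable with nonzero derivative, the circle $|\lambda|=e^{-\chi/2}$ is a natural boundary. This confirms a prediction of Ruelle and of Baladi–Marmi–Sauzin.

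## 1. Results

Let $f$ be an interval map with an absolutely continuous invariant probability measure (acip) $\mu=\rho\,dx$. The susceptibility function of a perturbation $X$ and an observable $A$ is
$$\Psi(\lambda)=\sum_{n\ge0}\kappa_n\lambda^n,\qquad \kappa_n=\int X\,(A\circ f^n)'\,d\mu .$$

### Previous work

Ruelle [R1] proved that $\Psi$ is meromorphic in $\mathbb C$, with no pole at $1$, for analytically expanding maps with full branches and nondegenerate critical points. Jiang and Ruelle [JR] treated analytically expanding postcritically finite unimodal maps and excluded poles on the unit circle. They expressed the hope that Collet–Eckmann maps could be analysed similarly.

For infinite critical orbits, Ruelle [R2] and Baladi–Smania [BS1] described the singularities of $\rho$ and proved linear response within conjugacy classes. Ruelle [R2, §0] suggested that $\Psi$ may have a natural boundary separating $0$ from $1$. Baladi, Marmi and Sauzin [BMS] proved that the unit circle is a natural boundary for *piecewise expanding* unimodal maps with dense critical orbit. For smooth maps they record the expectation of a natural boundary on a circle of radius less than $1$ ([BMS, end of §1]; see also [B]).

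The later papers [BS2, S] study fractional variants of $\Psi$ at Misiurewicz parameters. I know of no smooth map for which the natural boundary had been proved.

### Setting

Let $J_1,\dots,J_p$ be compact intervals with disjoint interiors. Let $J$ be their union and $\partial J$ the set of their endpoints. Throughout, $f:J\to J$ is $C^\infty$, $f(J_l)=J_{l+1\bmod p}$, and:

1. every subinterval of any $J_l$ is mapped onto $J_1$ by some iterate (*exactness*);
2. every point of $\mathcal C=\{x\in J:f'(x)=0\}$ is a critical point of finite order;
3. every periodic orbit in $J$ has multiplier of modulus greater than $1$.

The functions $X\in C^\infty(J)$ and $A\in C^1(J)$ are real. We extend $f,X,A$ to compactly supported functions on $\mathbb R$ of the same regularity.

**Theorem A.** *If every critical orbit is finite, then $f$ has a unique acip, and $\Psi$ extends meromorphically to $\mathbb C$ with no pole on the unit circle.*

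This contains the theorems of [R1] and [JR]. It needs neither analyticity nor analytic expansion, and it allows any number of critical points, any critical orders and any critical relations.

For $c\in\mathcal C$ put $v_n=f^{n+1}(c)$ and $D_n=Df^n(v_0)$. Call $f$ **Lyapunov regular** if, for every $c\in\mathcal C$, we have $f''(c)\ne0$ and the limit
$$\chi_c=\lim_{n\to\infty}\tfrac1n\log|D_n|$$
exists and is positive.

Fix a smooth function $\omega_c$ equal to $1$ near $c$, supported in an interval of $J\setminus\partial J$ that contains no other critical point. Define
$$U_c(\lambda)=\sum_{k\ge0}\frac{X(v_k)}{D_k}\lambda^{-k},\qquad \Sigma_c(\lambda)=\sum_{n\ge0}b_n\lambda^n,\qquad b_n=\int\omega_c(x)\,(A\circ f^n)'(fx)\,dx .$$

**Theorem B.** *Let $f$ be Lyapunov regular. It has a unique acip, and $\Psi=\Psi_0+\sum_{c\in\mathcal C}\Psi_c$, where $\Psi_0$ is holomorphic in a disc of radius greater than $1$. The functions $\Psi_c$ and $\Sigma_c$ are holomorphic for $|\lambda|<e^{-\chi_c/2}$, and*
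$$\Psi_c=\rho_c\,U_c\,\Sigma_c+H_c\qquad\text{for } e^{-\chi_c}<|\lambda|<e^{-\chi_c/2}.$$
*Here $\rho_c>0$ is a constant, and $U_c,H_c$ are holomorphic for $|\lambda|>e^{-\chi_c}$.*

Call $c$ **typical** if $\frac1N\sum_{n<N}\delta_{v_n}\to\mu$ weakly and $\chi_c=\int\log|f'|\,d\mu$. A circle is a *natural boundary* of a function holomorphic inside it if there is no meromorphic continuation across any of its arcs.

**Theorem C.** *Let $f$ be Lyapunov regular and $c\in\mathcal C$. The circle $|\lambda|=e^{-\chi_c/2}$ is a natural boundary of $\Sigma_c$ in each of the following cases.*

*(i) The orbit of $c$ is infinite, and $A$ lies in a certain residual subset of $C^r(J)$. Here $r\in\{1,2,\dots,\infty\}$ is arbitrary.*

*(ii) The point $c$ is typical, and $A$ is any $C^1$ function with $A'\not\equiv0$ on $J$.*

**Corollary D.**

*(a) Let $f$ be Lyapunov regular with one critical point, and suppose $X(v_k)\neq0$ for some $k$. Then $\Psi$ is meromorphic in $\mathbb C$ for every $A$ if and only if the critical orbit is finite. If the orbit is infinite, then for generic $A$ the circle $|\lambda|=e^{-\chi_c/2}$ is a natural boundary of $\Psi$.*

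*(b) For Lebesgue almost every $t\in[-\frac14,2]$ such that $f(x)=t-x^2$ has no attracting cycle, the circle*
$$|\lambda|=\exp\Big(-\frac12\int\log|f'|\,d\mu\Big)<1$$
*is a natural boundary of $\Psi$, simultaneously for all $X\in C^\infty$ and $A\in C^1$ such that neither $X$ nor $A'$ vanishes identically on $\operatorname{supp}\mu$.*

These results concern $\Psi$ only; nothing is claimed about differentiability of $f\mapsto\mu$. Collet–Eckmann maps for which $\chi_c$ does not exist are not covered.

### Method and credits

We use Benedicks–Carleson binding with smooth cutoffs, as in [BS1]. The form of Theorem B follows the piecewise expanding case [BMS, Theorem 1.1] and the informal discussion in [R2, §17]. Half-derivatives appear in this subject in [BS2]. Unstable manifolds in the natural extension go back to Ledrappier [L].

The idea of comparing right limits of the coefficient sequence is due to Agmon and Breuer–Simon [BrS]. The criterion used in [BMS] needs bounded coefficients. Our normalised coefficients carry the factor $|D_n|^{1/2}e^{-n\chi_c/2}$, about which we know only that it is $e^{o(n)}$. Lemma 6 is the new tool that deals with this.

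Below, $C$ denotes constants that may change from line to line. When $c$ is fixed we write $\chi=\chi_c$.

## 2. Distortion and expansion

A point is *precritical* if its orbit, including the point itself, meets $\mathcal C$.

Every point of $\partial J$ has a preimage in $\mathcal C\cup\partial J$. Hence it is postcritical or lies on a cycle contained in $\partial J$. In the Lyapunov regular case, therefore, no point of $\partial J$ is precritical.

**Lemma 1.** *There is $a>0$ with the following property. Suppose $Df^n(x)\ne0$, $\Lambda\ge\sum_{i<n}|Df^i(x)|^2/|Df^{i+1}(x)|$ and $|y-x|\le a/\Lambda$. Then*
$$\Big|\log\frac{Df^n(y)}{Df^n(x)}\Big|\le\frac{\Lambda|y-x|}{2a}.$$
*In particular the ratio lies in $[\frac12,2]$.*

*Proof.* Take $a=1/(8\sup|f''|)$. By induction on $n$, we have $|f^iy-f^ix|\le2|Df^i(x)||y-x|$ for $i<n$. Thus
$$\Big|\frac{f'(f^iy)}{f'(f^ix)}-1\Big|\le\frac{|y-x|}{4a}\,\frac{|Df^i(x)|^2}{|Df^{i+1}(x)|}\le\frac14 .$$
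Sum over $i$, using $|\log(1+t)|\le2|t|$. ∎

For Lyapunov regular $f$ and $c\in\mathcal C$, put
$$\Lambda_n=1+\sum_{i<n}\frac{D_i^2}{|D_{i+1}|},\qquad r_k=e^{-0.55\chi k}.$$
Then $|D_n|\le C\Lambda_n$, and
$$\Lambda_n=e^{\chi n+o(n)},\qquad r_k|D_k|=e^{0.45\chi k+o(k)},\qquad r_k^2|D_k|=e^{-0.1\chi k+o(k)}.\tag{1}$$

**Lemma 2.** *Put $x=c+r_kt$. As $k\to\infty$, we have $f^{k+1}(x)-v_k\to0$ and $Df^k(fx)/D_k\to1$ in $C^4$, as functions of $t\in[-1,1]$.*

*Proof.* Let $y_i(t)=f^{i+1}(x)-v_i$ and $Y_i=\|y_i\|_{C^4}/|D_i|$. Then $Y_0\le Cr_k^2$. As long as $\|y_i\|_{C^4}\le1$, Taylor's formula gives
$$Y_{i+1}\le Y_i\big(1+CY_iD_i^2/|D_{i+1}|\big).$$
Since $r_k^2\Lambda_k\to0$, induction gives $Y_i\le2Y_0$ for all $i\le k$ when $k$ is large. This proves the first assertion. It also shows that $\sum_{i<k}\log\big(f'(v_i+y_i)/f'(v_i)\big)$ has $C^4$ norm at most $Cr_k^2\Lambda_k$, which proves the second. ∎

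Since $f''(c)\neq0$, it follows that for large $k$ and $0\le l\le3$,
$$\big|(1/Df^{k+1})^{(l)}(x)\big|\le\frac{C\,r_k^{-l}}{r_k|D_k|}\qquad\text{if }\ \tfrac12r_{k+1}\le|x-c|\le r_k.\tag{2}$$

We quote three results for smooth exact interval maps with nonflat critical points and only repelling cycles.

* **Mañé's theorem** [MS, Ch. III]. Derivatives grow exponentially along any orbit that stays outside a neighbourhood of $\mathcal C$.
* **The Koebe principle** ([SV, Theorem C]; see [RL, Lemma 2.1]). There is $\epsilon\in(0,1)$ such that, if $\delta<\epsilon$ and $f^n$ maps an interval diffeomorphically onto $B(y,\delta)$, then $f^n$ has uniformly bounded distortion on the part mapped onto $B(y,\epsilon\delta)$.
* **Bounded backward contraction** ([BvS]; see [BLS, Lemma 2.3]). Suppose all critical points are nondegenerate and satisfy $\sum_n|D_n|^{-1/3}<\infty$. Then there is $b>0$ such that, for some arbitrarily small values of $\delta$, we have $|Df^n(x)|\ge b$ whenever $n$ is the first entry time of $x$ into $B(\mathcal C,\delta)$.

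**Lemma 3.** *Let $f$ be postcritically finite or Lyapunov regular. If $x\in J$ is not precritical, then $\sup_n|Df^n(x)|=\infty$.*

*Proof.* Passing to $f^p$, we may assume $p=1$.

Suppose $f$ is postcritically finite. Let $P$ be the union of $\partial J$ and the postcritical set; it is finite and forward invariant. If the orbit of $x$ lands in $P$, it lands on a repelling cycle and we are done.

Otherwise the orbit does not converge to $P$, because cycles repel. So for some small $\delta$ we have $\operatorname{dist}(f^nx,P)\ge\delta$ for infinitely many $n$. For these $n$, the interval $B(f^nx,\delta)$ pulls back diffeomorphically to a neighbourhood of $x$. By exactness the lengths of these neighbourhoods tend to $0$. The Koebe principle gives the claim.

Suppose $f$ is Lyapunov regular. By Mañé's theorem we may assume that the orbit accumulates on $\mathcal C$. Then there are times $n$ with $|Df^n(x)|\ge b$ and $f^nx$ arbitrarily close to $\mathcal C$. Apply (2) with $l=0$ at $f^nx$, and use (1). ∎

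## 3. Smooth inducing

Let $L$ be the transfer operator of $f$ on $L^1(J)$. For a diffeomorphism $g$, write $g_*u=(u/|g'|)\circ g^{-1}$. Then $(g_*u)'=g_*(\mathcal D_gu)$, where $\mathcal D_gu=(u/g')'$.

Let $\mathcal B_r$ consist of the functions on $J$ whose restriction to each $J_l$, extended by zero, lies in $W^{r,1}(\mathbb R)$. Its norm is $\|u\|_r=\|u^{(r)}\|_{L^1}$.

A *scheme* consists of an integer $m\ge0$ and countably many triples $(g_i,\eta_i,\tau_i)$, with integers $\tau_i\ge1$, such that:

* $g_i$ is a smooth diffeomorphism on an open interval $V_i$, it maps each $V_i\cap J_l$ into some $J_{l'}$, and $f^m\circ g_i=f^{m+\tau_i}$;
* $0\le\eta_i\in C_c^\infty(V_i)$, and $\sum_i\eta_i=1$ almost everywhere on $J$.

Write $\mathcal D_{g_i}^r(\eta_iu)=\eta_i(g_i')^{-r}u^{(r)}+\sum_{l<r}a_{il}u^{(l)}$. The scheme has *order* $r\ge1$ and *radius* $R>1$ if
$$R^{\tau_i}\le\tfrac12|g_i'|^r\ \text{ on }\operatorname{supp}\eta_i,\qquad \sum_iR^{\tau_i}\Big(\|\eta_i\|_{L^1}+\sum_{l<r}\|a_{il}\|_{L^1}\Big)<\infty.\tag{3}$$

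**Proposition 4.** *Suppose there is a scheme of order $r$ and radius $R$.*

*(a) There is a unique acip. It is ergodic, its density is bounded below on $J$ by a positive constant, and*
$$\rho=\sum_i\sum_{0\le n<\tau_i}L^{m+n}(\eta_i\psi)\tag{4}$$
*for a nonnegative $\psi\in\mathcal B_r$. The same $\psi$ works for every order that the scheme has.*

*(b) For $u\in\mathcal B_r$ and bounded $A$, the series $\sum_nz^n\int u\,A\circ f^n\,dx$ extends meromorphically to $|z|<R$.*

*(c) There is $\vartheta<1$ such that $\big|\int u\,A\circ f^n\,dx\big|\le C\vartheta^n\|u\|_r\|A\|_\infty$ whenever $u\in\mathcal B_r$ has integral zero on each $J_l$.*

*Proof.* Put $T(z)u=\sum_iz^{\tau_i}(g_i)_*(\eta_iu)$. By (3), for $|z|\le R$,
$$\|T(z)u\|_r\le\tfrac12\|u\|_r+\sum_{l<r}\int a_l\,|u^{(l)}|\qquad\text{with } a_l\in L^1 .$$
Split each $a_l$ into a bounded function and a function of small $L^1$ norm. For $l<r$ we have $\|u^{(l)}\|_\infty\le C\|u\|_r$ and $\|u\|_l\le\delta\|u\|_r+C_\delta\|u\|_0$. Hence
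$$\|T(z)u\|_r\le\tfrac34\|u\|_r+C\|u\|_0 .\tag{5}$$
The embedding $\mathcal B_r\subset L^1$ is compact, so by Nussbaum's formula $T(z)$ has essential spectral radius at most $\frac34$. Since $T(0)=0$, the analytic Fredholm theorem shows that $(1-T(z))^{-1}$ is meromorphic for $|z|<R$.

For $|z|=1$, the operator $T(z)$ has norm at most $1$ on $L^1$. By (5) it is power bounded on $\mathcal B_r$, so its Cesàro means converge there to a projection of finite rank. By density, the Cesàro means of any $u\in L^1$ converge in $L^1$ to an element of the range of this projection. Consequently every $L^1$ fixed point of $T(z)$ lies in $\mathcal B_r$. Also $T(1)$, which preserves positivity and integrals, has a nonzero fixed point $\psi\ge0$.

(a) Define $\rho\in L^1$ by (4), scaling $\psi$ so that $\int\rho=1$. Then $L\rho-\rho=L^m(T(1)\psi-\psi)=0$. The continuous function $\psi$ is bounded away from zero on some interval, and $\rho\ge L^{m+n}\psi$ for all $n$. Exactness gives the lower bound on $\rho$.

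Let $e$ be bounded, with $e\circ f=ze$ almost everywhere and $|z|=1$. Then $e\circ g_i=z^{\tau_i}e$, so $T(z)(e\psi)=e\psi$. Thus $e\psi\in\mathcal B_r$, and $e$ has a continuous version on some interval. So there are intervals on which $e$ has arbitrarily small essential oscillation. By exactness, $e$ is almost everywhere constant on each $J_l$.

Taking $z=1$ gives ergodicity, and hence uniqueness. By ergodicity every $L^2(\mu)$ eigenfunction is bounded, so it too is constant on each $J_l$.

(b) For $|z|<1$ put $\ell_z(u)=\sum_{n\ge0}z^n\int u\,A\circ f^{m+n}$. Splitting $u=\sum_i\eta_iu$ gives
$$\ell_z(u)=E_z(u)+\ell_z(T(z)u),\qquad E_z(u)=\sum_i\sum_{n<\tau_i}z^n\int\eta_iu\,A\circ f^{m+n}.$$
By (3), $E_z$ is holomorphic for $|z|<R$. So $\ell_z=E_z(1-T(z))^{-1}$ is meromorphic there, as a bounded bilinear form in $(u,A)$.

(c) For such $u$, the function $u/\rho\in L^2(\mu)$ is orthogonal to all eigenfunctions. By the mean ergodic theorem, for each $|z|=1$ the Cesàro means of $z^n\int u\,A\circ f^n$ tend to $0$. Thus $(1-t)\ell_{tz}(u)\to0$ as $t\uparrow1$. The restriction of $\ell_z$ to these $u$ therefore has no pole in the closed unit disc, and Cauchy's estimates give (c). ∎

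## 4. Proof of Theorem A

We attach an expanding local diffeomorphism $g_x$ to each $x\in J$. If $x$ is not precritical, Lemma 3 gives $\tau$ with $|Df^\tau(x)|>2$, and we take $g_x=f^\tau$.

If $x$ is precritical, choose $m_x$ such that $y=f^{m_x}(x)$ is periodic. In a smooth coordinate $t$ centred at $x$ we have $f^{m_x}=y\pm t^\ell$ for some integer $\ell$. Choose $\tau$ with $f^\tau(y)=y$ and $Df^\tau(y)>2^\ell$. Then $f^{m_x+\tau}=y\pm t^\ell h(t)$, where $h$ is smooth and $h(0)>2^\ell$. The map $g_x:t\mapsto t\,h(t)^{1/\ell}$ satisfies
$$g_x(x)=x,\qquad g_x'(x)>2,\qquad f^n\circ g_x=f^{n+\tau}\quad(n\ge m_x).\tag{6}$$

Cover $J$ by finitely many small intervals on which $|g_x'|>2$. Take a subordinate partition of unity, and let $m$ be the largest $m_x$ used. This is a finite scheme. For every $R>1$, it has order $r$ and radius $R$ once $r$ is large.

By Proposition 4(a), $\rho$ is a finite sum of terms $L^ku$ with $u\in\mathcal B_\infty=\bigcap_r\mathcal B_r$. Such a term contributes $I_{n+k}(q)$ to $\kappa_n$, where
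$$I_n(q)=\int q\,(A\circ f^n)'\,dx,\qquad q=\frac{u\cdot X\circ f^k}{Df^k}.$$

If $\tilde q\in\mathcal B_\infty$, then $I_n(\tilde q)=-\int\tilde q'\,A\circ f^n$. By Proposition 4(b) and (c), the series $\sum_n I_n(\tilde q)\lambda^n$ is meromorphic in $\mathbb C$, with no pole in the closed unit disc.

The function $u$ is flat on $\partial J$. Hence, modulo $\mathcal B_\infty$, $q$ is a finite sum of functions $q_x=t^{-d}\times(\text{smooth})$. Here $x\notin\partial J$ is a zero of $Df^k$ of order $d$, and $q_x$ is supported as close to $x$ as we wish.

Let $Sq=q\circ g_x^{-1}$ and $\gamma=g_x'(x)$. By (6), $I_{n+j\tau}(q_x)=I_n(S^jq_x)$ for $0\le j\le d$ and $n\ge\max(k,m_x)$. All these integrands are bounded. On the polar parts $t^{-1},\dots,t^{-d}$, the map $S$ is triangular with eigenvalues $\gamma,\dots,\gamma^d$. Thus $\tilde q=\prod_{j=1}^d(S-\gamma^j)q_x$ lies in $\mathcal B_\infty$, and
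$$\prod_{j=1}^d(1-\gamma^j\lambda^\tau)\sum_{n\ge k}I_n(q_x)\lambda^n=\text{polynomial}+\lambda^{d\tau}\sum_{n\ge0}I_n(\tilde q)\lambda^n .$$
The product on the left has no zero on the unit circle, because $\gamma>2$. ∎

## 5. Proof of Theorem B

### The density

Fix an even function $\zeta\in C_c^\infty(-1,1)$ that equals $1$ on $[-\frac12,\frac12]$ and is nonincreasing on $[0,1]$. For each $c$ put $\zeta_k(x)=\zeta((x-c)/r_k)$.

Fix $k_0$ so large that the balls $B(c,r_{k_0})$ are disjoint, $\omega_c=1$ on $B(c,r_{k_0})$, and the ratio in Lemma 2 lies in $[\frac12,2]$ for $k\ge k_0$.

We build a scheme with $m=0$. Choose a neighbourhood $V_x$ of each $x\in J$ as follows.

* If $x$ is not precritical, Lemma 3 gives $\tau_x$ and $V_x$ with $|Df^{\tau_x}|\ge4$ on $V_x$.
* If $f^{n_x}(x)=c$, let $f^{n_x}$ map $V_x$ diffeomorphically, with derivative bounded away from zero, into $B(c,r_{k_0}/2)$. By (1) and (2), we can shrink $V_x$ so that, for every $k$, we have $|Df^{n_x+k+1}|\ge4$ on the part of $V_x$ where $(\zeta_k-\zeta_{k+1})\circ f^{n_x}\ne0$.

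Take a finite subcover and a subordinate partition of unity $(\xi_x)$. A patch of the first kind gives the triple $(f^{\tau_x},\xi_x,\tau_x)$. A patch of the second kind gives, for each $k\ge0$ and each side of $x$, the triple
$$g=f^{n_x+k+1},\qquad \eta=\xi_x\cdot(\zeta_k-\zeta_{k+1})\circ f^{n_x}\ \text{ on that side},\qquad\tau=n_x+k+1 .$$
Triples with $\eta=0$ are discarded.

For these triples, (1) and (2) give $|g'|\ge\max(4,C^{-1}e^{0.4\chi k})$. For $r\le3$, the coefficients $a_{il}$ are $O\big((r_k^2|D_k|)^{-r}\big)$, on supports of length $O(r_k)$. Their $L^1$ norms are therefore at most $e^{-0.25\chi k+o(k)}$. So (3) holds for both $r=1$ and $r=3$, with some $R>1$.

Proposition 4 gives $\psi\in\mathcal B_3$. Put $\psi_c=\sum_xL^{n_x}(\xi_x\psi)\in\mathcal B_3$, summed over the patches with $f^{n_x}(x)=c$. The sums over $k$ in (4) telescope, and we get
$$\rho=\psi_0+\sum_{c}\sum_{k\ge0}L^{k+1}(\zeta_{k+1}\psi_c).\tag{7}$$
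Here $\psi_0\in\mathcal B_3$ is the sum of the $\psi_c$ and of the terms $L^n(\xi_x\psi)$ with $n<\tau_x$ or $n<n_x$. The latter terms vanish near $\mathcal C$, so $\psi_0=\psi_c$ near $c$.

The $k$-th term in (7) has mass $O(r_k)$. Its support avoids $\mathcal C$ and lies within $Cr_k^2|D_k|$ of $v_k$, while
$$\operatorname{dist}(v_k,\mathcal C)\ge C^{-1}|D_{k+1}/D_k|=e^{-o(k)}.$$
So these terms together give mass $o(\delta)$ to $B(c,\delta)$. Since $\rho$ is bounded below, $\rho_c:=\psi_c(c)$ is positive.

### The coefficients $\kappa_n$

The term $\psi_0$ contributes $-\int(X\psi_0)'A\circ f^n=O(\vartheta^n)$ to $\kappa_n$. The $k$-th term of (7) contributes
$$\int\zeta_{k+1}\psi_c\,\frac{X\circ f^{k+1}}{Df^k\circ f}\,(A\circ f^{n+k})'\circ f=\rho_c\frac{X(v_k)}{D_k}\,b_{n+k}+\int q_k\,(A\circ f^{n+k+1})',$$
where
$$q_k=\frac{N_k}{D_kf'},\qquad N_k=\zeta_{k+1}\psi_c\,(X\circ f^{k+1})\,\frac{D_k}{Df^k\circ f}-\rho_cX(v_k)\,\omega_c .$$

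Note that $N_k(c)=0$. By Lemma 2, in the variable $t=(x-c)/r_k$ the functions $N_k$ are bounded in $W^{3,1}[-1,1]$. The formula $N(t)/t=\int_0^1N'(st)\,ds$ then shows that $q_k\in\mathcal B_2$, and that for large $k$ the functions $r_kD_kq_k$ are bounded in $W^{2,1}[-1,1]$. For $|x-c|\ge r_k$ we have $D_kq_k=-\rho_cX(v_k)\omega_c/f'$. Therefore
$$\|q_k'\|_{L^1}\le\frac C{r_k|D_k|}\le Ce^{-0.4\chi k},\qquad \|q_k''\|_{L^1}\le\frac C{r_k^2|D_k|}\le Ce^{0.2\chi k}.$$
Integrate by parts and use Proposition 4(c) with $r=1$:
$$\Big|\int q_k(A\circ f^{n+k+1})'\Big|\le C\min\big(e^{-0.4\chi k},\ \vartheta^ne^{0.2\chi k}\big)\le C\vartheta^{n/2}e^{-0.1\chi k}.$$
Summing over $k$ and $c$ gives
$$\kappa_n=\sum_c\rho_c\sum_{k\ge0}\frac{X(v_k)}{D_k}\,b_{n+k}+O(\vartheta^{n/2}).\tag{8}$$

### The coefficients $b_n$

For a bounded, locally Lipschitz $G:\mathbb R\to\mathbb R$ and $\sigma=\pm1$, define the one-sided half-derivative
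$$\partial_\sigma G(x)=\int_0^\infty\big(G(x+\sigma u)-G(x)\big)\,u^{-3/2}\,du .$$
It satisfies
$$\partial_\sigma\big[G(x_0+d\,\cdot)\big](u)=|d|^{1/2}\,\partial_{\sigma\operatorname{sgn}d}\,G(x_0+du).\tag{9}$$
By dominated convergence, $\partial_\sigma G_i(u_i)\to\partial_\sigma G(u)$ if $u_i\to u$ and $G_i\to G$ locally uniformly, with uniform sup bounds and uniform local Lipschitz bounds.

Write $f=v_0+\sigma_ct^2$ in a smooth coordinate $t$ near $\operatorname{supp}\omega_c$, where $\sigma_c=\pm1$. Then
$$b_n=\int_0^\infty w(u)\,(A\circ f^n)'(v_0+\sigma_cu)\,du,\qquad w(u)=\frac{\tilde\omega(\sqrt u)+\tilde\omega(-\sqrt u)}{2\sqrt u},$$
with $\tilde\omega\in C_c^\infty$ and $\tilde\omega(0)>0$. The function $w'(u)+\frac12\tilde\omega(0)u^{-3/2}$ is integrable on $(0,\infty)$. Integration by parts gives
$$b_n=\tfrac12\sigma_c\tilde\omega(0)\,h_n+O(\|A\|_\infty),\qquad h_n:=\partial_{\sigma_c}(A\circ f^n)(v_0).\tag{10}$$
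Split the integral defining $h_n$ at $u=a/\Lambda_n$ and use Lemma 1. This gives
$$|h_n|+|b_n|\le C\|A\|_{C^1}\Lambda_n^{1/2}.\tag{11}$$

Let $\Psi_c$ be the generating function of the $c$-term in (8), and $\Psi_0$ that of the error term. By (1) and (11), $\Psi_c$ and $\Sigma_c$ converge for $|\lambda|<e^{-\chi/2}$. Rearranging the absolutely convergent double series in the annulus gives the formula of Theorem B, with
$$H_c(\lambda)=-\rho_c\sum_{0\le i<k}\frac{X(v_k)}{D_k}\,b_i\,\lambda^{i-k}.$$
This series and $U_c$ converge for $|\lambda|>e^{-\chi}$. ∎

## 6. Proof of Theorem C(i)

Let $\mathbb D$ be the open unit disc, and let $U$ be an open disc of radius less than $1$ centred at $-1$.

**Lemma 5.** *There is $\theta_0\in(0,\pi)$, depending only on $U$, with the following property. For each $\xi\in(0,\frac14)$ there are $\alpha>0$, a compact set $\Gamma\subset\mathbb D\cup U$ and, for every large $N$, weights $w_n\in[0,1]$ such that:*

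* *$w_n=0$ for $n\notin[1,N]$, and $w_n=1$ for $2\xi N\le n\le(1-\xi)N$;*
* *every $F=\sum\beta_nz^n$ holomorphic in $\mathbb D\cup U$ satisfies*
$$\Big|\sum_nw_n\beta_ne^{in\theta}\Big|\le e^{-\alpha N}\sup_\Gamma|F|\qquad(\theta_0\le|\theta|\le\pi).$$

*Proof.* Let $k=\lfloor\xi N\rfloor$, and define the weights by
$$W(y)=\sum_nw_ny^n=(1+y+\dots+y^{N-2k})\big(y(1+y)/2\big)^k .$$
They have the first property. The sum to be estimated equals $\frac1{2\pi i}\oint F(z)W(e^{i\theta}/z)\,dz/z$.

Let $U'$ be a smaller concentric disc and $\Gamma_0=\partial(\mathbb D\cup U')$. Choose $\theta_0$ so that $e^{i\theta}\in U'$ for $\theta_0\le|\theta|\le\pi$. For such $\theta$ and $z\in\Gamma_0$, the point $y=e^{i\theta}/z$ satisfies $|y|\le1$ and $y\neq1$. By compactness, $|y(1+y)/2|\le e^{-2\delta}$ for some $\delta>0$.

Integrate over $\Gamma=t\Gamma_0$, with $t<1$ close to $1$. There $|W|\le Nt^{-N}e^{-\delta k}$, which is exponentially small in $N$ if $t$ is close enough to $1$. ∎

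For $|\lambda_0|=e^{-\chi/2}$, put $\beta_n=\lambda_0^nb_n$ and $F_A(z)=\Sigma_c(\lambda_0z)$. The observables for which the conclusion of (i) fails are covered by countably many sets of the form
$$\{A\in C^r(J):F_A\text{ extends holomorphically to }\mathbb D\cup U,\ \sup_U|F_A|\le K\}.$$
Each is convex and symmetric, and is closed by (11) and Montel's theorem. It suffices to show that none has interior.

Suppose one does. It then contains a neighbourhood of $0$. So for some finite $s\ge1$ and all $A\in C^r(J)$, Lemma 5 with $\xi=\frac15$ gives
$$\Big|\sum_mw_m\beta_me^{im\theta}\Big|\le Ce^{-\alpha N}\|A\|_{C^s}\qquad(\theta_0\le|\theta|\le\pi).\tag{12}$$
Choose a smooth function $\Theta$ on the circle, supported in this arc, with $\int\Theta=1$. Choose $N_0$ with $\sum_{|j|>N_0}\big|\int\Theta e^{ij\theta}d\theta\big|\le\frac12$.

The set $Q$ of points of period at most $N_0$ is a finite union of repelling cycles. The infinite orbit $(v_n)$ cannot converge to $Q$, so infinitely many $v_n$ stay a fixed distance from $Q$. By compactness there is $\delta_0>0$ such that, for each of these $n$, distinct elements of
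$$S=\{m:|v_m-v_n|\le\delta_0\}$$
differ by more than $N_0$. Take such an $n$, large, and put
$$N=2n,\qquad\delta=e^{-\alpha n/s},\qquad A(x)=\delta^{1/2}\zeta\big((x-v_n)/\delta\big).$$
Then $w_n=1$, and the right side of (12) is $O(e^{-\alpha n})$.

Let $m\le N$ with $m\notin S$. By Lemma 1, $A(f^m(v_0+\sigma_cu))=0$ for $0\le u\le1/(C\Lambda_m)$. Hence $|h_m|\le C\delta^{1/2}\Lambda_m^{1/2}$, and (10) gives $|\beta_m|\le\delta^{1/2}e^{o(n)}$. It follows that
$$P(\theta)=\sum_{m\in S}w_m\beta_me^{im\theta}$$
is exponentially small in $n$ on $\operatorname{supp}\Theta$.

The integrand of $h_n$ is nonpositive. By Lemma 1, it equals $-\delta^{1/2}u^{-3/2}$ for $2\delta/|D_n|\le u\le4\delta/|D_n|$. Thus $|h_n|\ge C^{-1}|D_n|^{1/2}$ and $|\beta_n|\ge e^{-o(n)}$.

Let $m_0\in S$ maximise $|w_m\beta_m|$. The gaps in $S$ give
$$\Big|\int P\,\Theta\,e^{-im_0\theta}d\theta\Big|\ge\tfrac12|w_{m_0}\beta_{m_0}|\ge\tfrac12|\beta_n|\ge e^{-o(n)}.$$
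This contradicts the exponential smallness of $P$. ∎

## 7. Trigonometric polynomials with a spectral gap

The next lemma says that, around a fixed proportion of the integers, such a polynomial is controlled in the whole plane by its nearby integer values. The proof uses multipliers in the spirit of Beurling and Malliavin, and a Christoffel function estimate of Máté–Nevai type.

**Lemma 6.** *Let $0<\theta_0<\theta_1<\pi$. There are $\nu,\varepsilon_0\in(0,1)$ and $C$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and let $P$ be a trigonometric polynomial of integer period $N$ with frequencies in $[-\theta_0,\theta_0]$. Then at least $\nu N$ integers $n\in[1,N]$ satisfy*
$$|P(n+x+iy)|\le C\,e^{\varepsilon|x|+\theta_1|y|}\,\max_{j\in\mathbb Z}e^{-\varepsilon|j|}|P(n+j)|\qquad(x,y\in\mathbb R).\tag{13}$$

*Proof.* Assume $P\neq0$. Put $\gamma=\theta_1-\theta_0$ and
$$s(x)=\max_{j\in\mathbb Z}\big(\log|P(j)|-\varepsilon|x-j|\big).$$
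This function is $N$-periodic and $\varepsilon$-Lipschitz.

For any function with these two properties, write $s(x+iy)$ for its Poisson extension and put
$$s^\sharp(x)=\sup_{y>0}|s(x+iy)-s(x)|/y .$$
Up to sign, $\partial_ys$ is the Poisson integral of the conjugate function of $s'$. The $L^2$ maximal inequality therefore gives, with an absolute constant $C_0$,
$$\int_0^N(s^\sharp)^2\le C_0\varepsilon^2N.\tag{14}$$

Let $\mathcal V$ be the space of trigonometric polynomials of period $N$ with frequencies in $[0,\gamma]$. Give it the Hilbert norm $\|m\|^2=\int_0^N|m|^2e^{2s}$. Put
$$K(x)=\sup_{\|m\|=1}|m(x)|^2,\qquad\tilde s=-\tfrac12\log K,\qquad k=Ke^{2s}.$$
Using an orthonormal basis, we get
$$\int_0^Nk=\dim\mathcal V\ge\frac{\gamma N}{2\pi}.\tag{15}$$
Translation by $t$ preserves $\mathcal V$ and has norm at most $e^{\varepsilon|t|}$. Hence $\tilde s$ is also $\varepsilon$-Lipschitz.

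*Step 1: $k$ does not concentrate.* Each $m\in\mathcal V$ is a polynomial in $e^{2\pi ix/N}$. Reflecting zeros, which does not change $|m|$ on $\mathbb R$, we may assume that this polynomial has no zeros in $\mathbb D$.

For $|z|=1$, $|b|\ge1$ and $0<r<1$ we have $|rz-b|\ge r|z-b|$. Hence $|m(x)|\le e^{\gamma y}|m(x+iy)|$ for $y>0$.

For $0<y\le1$, the periodised Poisson kernel is at most $2/y$. Subharmonicity and Jensen's inequality then give
$$|m(x+iy)|^2e^{2s(x+iy)}\le2\|m\|^2/y .$$
Taking $y=1/(1+s^\sharp(x))$, we obtain $k\le C(1+s^\sharp)$. By (14), $\int_0^Nk^2\le CN$.

By (15) and Cauchy–Schwarz, the set $\{x\in(0,N]:k(x)\ge\gamma/4\pi\}$ has measure at least $2\nu N$, where $\nu>0$ depends only on $\gamma$. Choose $\varepsilon_0$ with $C_0\varepsilon_0^2\le\nu\gamma^2$, and apply (14) to $\tilde s$. We obtain a set $G\subset(0,N]$ of measure at least $\nu N$ on which
$$\tilde s\le s+C,\qquad\tilde s^\sharp\le\gamma.\tag{16}$$

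*Step 2: a bound for $P$ on the real line.* If $Q$ has period $N$ and frequencies in $(-\pi,\pi)$, then Cauchy–Schwarz and the discrete Parseval identity give $\sup_{\mathbb R}|Q|^2\le\sum_{j=1}^N|Q(j)|^2$. Apply this to $Q=P\cdot m(\cdot+t)$, where $m\in\mathcal V$ and $0\le t\le1$:
$$|P(x-t)|^2|m(x)|^2\le e^{2\varepsilon}\sum_{j=1}^N|m(j+t)|^2e^{2s(j+t)} .$$
Integrate in $t$ and maximise over $\|m\|=1$. This gives $\int_0^1|P(x-t)|^2dt\le e^{2\varepsilon}e^{2\tilde s(x)}$. So the function $q=|P|e^{-\tilde s}$ satisfies $\int_{x-1}^xq^2\le e^4$ for all $x$.

*Step 3: a bound in the plane.* In each open half-plane, $\log|P(x+iy)|-\theta_0|y|$ is subharmonic and bounded above. It is therefore at most the Poisson integral of $\tilde s+\log q$.

By Step 2 and Jensen's inequality, the Poisson integral of $\log q$ is at most $C+\frac12\log(1+1/|y|)$. The Poisson extension of $\tilde s$ is $\varepsilon$-Lipschitz in $x$. So for $x_0\in G$, (16) gives
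$$\log|P(x_0+x+iy)|\le s(x_0)+\varepsilon|x|+\theta_1|y|+C+\tfrac12\log(1+1/|y|).$$
The last term has bounded averages over unit discs, so the sub-mean-value inequality absorbs it into $C$. Thus (13) holds for $n=\lceil x_0\rceil$. There are at least $\nu N$ such integers. ∎

## 8. Proof of Theorem C(ii)

Let $c$ be typical, and suppose that $\Sigma_c$ continues across some arc. By (10), there are $\lambda_0$ with $|\lambda_0|=e^{-\chi/2}$ and a disc $U$ as in §6 such that
$$F(z)=\sum_n\beta_nz^n,\qquad\beta_n=\lambda_0^nh_n,$$
is holomorphic in $\mathbb D\cup U$. We will show that $A'\equiv0$ on $J$.

Take $\theta_0$ from Lemma 5 and any $\theta_1\in(\theta_0,\pi)$. Take $\nu,\varepsilon_0$ from Lemma 6, and put $\varepsilon=\min(\varepsilon_0,\chi/10)$.

### Step 1. Most times are regular

Call $n$ *regular* if
$$\big|\log|D_m/D_n|-(m-n)\chi\big|\le K+\tfrac\varepsilon2|m-n|\qquad\text{for all }m\ge0.\tag{17}$$
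We claim that $K$ can be chosen so that, for large $N$, all but $\nu N/4$ of the integers in $[1,N]$ are regular.

Since $\mu$ is ergodic, coboundaries of continuous functions are dense in the mean-zero subspace of $L^1(\mu)$. Given $\delta>0$, write
$$\log|f'|-\chi=g\circ f-g+e,\qquad g\text{ continuous},\qquad\int|e|\,d\mu<\delta .$$
The positive part $e^+$ is continuous. The averages of $e$ along $(v_n)$ tend to $0=\int e\,d\mu$. Since $|e|=2e^+-e$, typicality gives $\sum_{i<m}|e(v_i)|\le\delta m$ for all large $m$.

Apply the Hardy–Littlewood inequality on $\mathbb Z$ to $|e(v_i)|\,\mathbf 1_{0\le i<2N}$. With $K=2\sup|g|$, it shows that (17) holds for all $m\le2N$, except for at most $C\delta N/\varepsilon$ values of $n\le N$. For $m>2N$, use $\delta m\le2\delta(m-n)$. Taking $\delta$ small proves the claim.

Put $M_n=|\lambda_0|^n|D_n|^{1/2}=e^{o(n)}$. For regular $n$, summing a geometric series gives
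$$\Lambda_m\le C|D_n|\,e^{(m-n)\chi+\frac32\varepsilon|m-n|}.$$
By (11),
$$|\beta_m|\le CM_ne^{\varepsilon|m-n|}\qquad(m\ge0).\tag{18}$$

### Step 2. Interpolation at many regular times

Apply Lemma 5 with $\xi=\nu/20$. Take the discrete Fourier expansion of $(w_n\beta_n)_{n=1}^N$ and discard the frequencies with $\theta_0\le|\theta|\le\pi$. What remains is a polynomial $P$ as in Lemma 6, with
$$|P(n)-w_n\beta_n|\le Ce^{-\alpha N}\qquad(1\le n\le N).$$

Call $n$ *good for $N$* if it is regular, satisfies (13), and lies in $[3\xi N,(1-2\xi)N]$. For large $N$ there are at least $\nu N/3$ good integers.

For good $n$, the maximum in (13) is at most $CM_n$. For $|j|\le\xi N$ this follows from (18). For $|j|>\xi N$ it follows from $\sup_{\mathbb Z}|P|\le e^{o(N)}$.

Hence the entire function $\Phi(z)=P(n+z)/(\lambda_0^n|D_n|^{1/2})$ satisfies
$$|\Phi(x+iy)|\le C_1e^{\varepsilon|x|+\theta_1|y|},\tag{19}$$
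with $C_1$ independent of $n$ and $N$. Moreover, for each fixed $j\in\mathbb Z$,
$$\Phi(j)=\lambda_0^j\,|D_n|^{-1/2}h_{n+j}+o(1)\qquad(N\to\infty).\tag{20}$$

### Step 3. Limits along unstable manifolds

Let $\hat f$ be the shift on full orbits $\hat x=(x_j)_{j\in\mathbb Z}$ in $J$. Let $\hat\mu$ be the natural extension of $\mu$, and write $\pi_j\hat x=x_j$.

For a full orbit avoiding $\mathcal C$, define $d_j=d_j(\hat x)$ by $d_0=1$ and $d_{j+1}=f'(x_j)d_j$. Let $\mathcal K$ be the compact set of such orbits with
$$\big|\log|d_j|-j\chi\big|\le K+\tfrac\varepsilon2|j|\qquad(j\in\mathbb Z).$$
On $\mathcal K$, for $l\ge0$, both $|d_{-l}|$ and $\sum_{j<-l}d_j^2/|d_{j+1}|$ are at most $\delta_l:=C_2e^{-0.85\chi l}$, for a suitable constant $C_2$.

Put $\varphi^k(u)=f^k(x_{-k}+d_{-k}u)$. For $k\ge l$ we have $\varphi^k=\varphi^l\circ G_{k,l}$, where
$$G_{k,l}(u)=\big(f^{k-l}(x_{-k}+d_{-k}u)-x_{-l}\big)/d_{-l}.$$
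By Lemma 1,
$$G_{k,l}(0)=0,\qquad|\log G_{k,l}'(u)|\le\frac{\delta_l|u|}{2a}\quad\text{for }|u|\le a/\delta_l.\tag{21}$$

Fix a bounded interval. Applying (21) with one large $l$ shows that the $\varphi^k$ are uniformly Lipschitz on it. Applying (21) again gives $\varphi^k-\varphi^l=O(\delta_l)$ on it. Both estimates are uniform over $\mathcal K$.

Thus $\varphi^k$ converges locally uniformly to a map $\varphi_{\hat x}:\mathbb R\to\mathbb R$, which depends continuously on $\hat x\in\mathcal K$. Put $r_*=a/\delta_0$. On $[-r_*,r_*]$ we have $(\varphi^k)'\in[\frac12,2]$, so $\varphi_{\hat x}$ is bi-Lipschitz there.

Each shift $\hat f^j\hat x$ satisfies the same conditions with a larger $K$. So we may define
$$\varphi_{\hat x,j}(u)=\varphi_{\hat f^j\hat x}(d_ju)=\lim_{k\to\infty}f^{k+j}(x_{-k}+d_{-k}u),\qquad B_j^\sigma(\hat x,u)=\lambda_0^j\,\partial_\sigma(A\circ\varphi_{\hat x,j})(u).$$
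Let $Z_\sigma$ be the set of $\hat x\in\mathcal K$ for which some entire $\Phi$ satisfying (19) has $\Phi(j)=B_j^\sigma(\hat x,0)$ for all $j\in\mathbb Z$. It is compact, by continuity and Montel's theorem.

We claim that
$$\hat\mu(Z_+\cup Z_-)\ge\nu/3.\tag{22}$$

Put $\hat v_n=(v_{n+j})_{j\in\mathbb Z}$, with $v_i=v_0$ for $i<0$. Suppose $\hat v_n\to\hat x$ along a sequence of good integers, with $N\to\infty$. Then $\hat x\in\mathcal K$. Pass to a subsequence on which $\sigma=\sigma_c\operatorname{sgn}D_n$ is constant.

The estimates above use only the coordinates $x_{-k},\dots,x_0$, so they apply to the finite past of a regular time. Hence, for each $j$,
$$f^{n+j}(v_0+u/D_n)\to\varphi_{\hat x,j}(u)$$
locally uniformly, with uniform local Lipschitz bounds. By (9), the right side of (20) tends to $B_j^\sigma(\hat x,0)$. Montel's theorem gives $\hat x\in Z_\sigma$.

So any closed neighbourhood of $Z_+\cup Z_-$ in $J^{\mathbb Z}$ contains all the good $\hat v_n$ once $N$ is large. Typicality implies $\frac1N\sum_{n\le N}\delta_{\hat v_n}\to\hat\mu$. Each such neighbourhood therefore has measure at least $\nu/3$, which proves (22).

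### Step 4. One unstable manifold carries a set of positive length

By (22) and Poincaré recurrence, there are a sign $\sigma$ and a compact set $Z\subset Z_\sigma$ with $\hat\mu(Z)>0$ such that:

* $\pi_0Z$ avoids $\partial J$ and lies in a compact interval $V$ of length $r_*/4$;
* each $\hat x\in Z$ is a limit of points $\hat f^j\hat x\in\mathcal K$ with $j\to+\infty$, and also of such points with $j\to-\infty$.

For $\hat x\in Z$, let $W$ be the component of $f^{-k}(V)$ containing $x_{-k}$. It lies in $x_{-k}+d_{-k}[-r_*,r_*]$, and $f^k$ maps it diffeomorphically onto $V$ with distortion at most $4$.

For each $k$ there are finitely many such $W$, and their total length is bounded independently of $k$. They partition $Z$ into compact *classes of level $k$*, and these partitions refine as $k$ increases.

We have $\mu(\pi_{-k}Z)\ge\hat\mu(Z)$. By absolute continuity, the Lebesgue measure of $\pi_{-k}Z$ is bounded below independently of $k$. So $\pi_{-k}Z$ fills a definite proportion of some $W$. By bounded distortion, there is $\delta'>0$ such that every level has a class whose image under $\pi_0$ has Lebesgue measure at least $\delta'$.

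König's lemma gives a nested sequence of such classes. Let $Z'$ be their intersection. By compactness, $\pi_0Z'$ is the intersection of their images, so it has measure at least $\delta'$.

Fix $\hat x\in Z'$ such that $x_0$ is a density point of $\pi_0Z'$. Then $0$ is a density point of
$$E=\{u\in[-r_*,r_*]:\varphi_{\hat x}(u)\in\pi_0Z'\}.$$

Let $u\in E$, and choose $\hat y\in Z'$ with $y_0=\varphi_{\hat x}(u)$. The points $\hat x$ and $\hat y$ lie in the same class at every level. Hence
$$y_{-k}=x_{-k}+d_{-k}u_k,\qquad d_{-k}(\hat y)=a_kd_{-k},$$
where $u_k\to u$ and $a_k\in[\frac12,2]$. If $a'$ is a limit point of $(a_k)$, then $\varphi_{\hat y,j}(t)=\varphi_{\hat x,j}(u+a't)$ for all $j$ and $t$. By (9),
$$B_j^\sigma(\hat y,0)=\sqrt{a'}\,B_j^\sigma(\hat x,u).$$
Since $\hat x,\hat y\in Z_\sigma$, the sequence
$$\Delta_j=B_j^\sigma(\hat x,u)-B_j^\sigma(\hat x,0)$$
is interpolated by an entire function $\Phi$ with $|\Phi(x+iy)|\le Ce^{\varepsilon|x|+\theta_1|y|}$.

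### Step 5. The sequence $\Delta_j$ vanishes

Let $l$ be large and put $G=A\circ\varphi_{\hat x,-l}-A(x_{-l})$. By (21), $G$ is $C\delta_l$-Lipschitz on $[-a/\delta_l,a/\delta_l]$. It is bounded and $G(0)=0$, so $|G(y)|\le C\delta_l|y|$ on all of $\mathbb R$.

For $|t|\le r_*$ and $b=2r_*$,
$$\partial_+G(t)=\int_t^b\frac{G(y)-G(t)}{(y-t)^{3/2}}\,dy-\frac{2G(t)}{\sqrt{b-t}}+\int_b^\infty\frac{G(y)}{(y-t)^{3/2}}\,dy .$$
The first two terms are $O(\delta_l)$, and so is the $t$-derivative of the third. The same argument applies to $\partial_-$. Therefore
$$|\Delta_{-l}|\le Ce^{\chi l/2}\delta_l\le Ce^{-0.35\chi l}.\tag{23}$$

Consider Lindelöf's integral
$$I(t)=\frac1{2i}\int_{\operatorname{Re}z=-1/2}\frac{\Phi(z)\,t^z}{\sin\pi z}\,dz .$$
It is holomorphic in the sector $|\arg t|<\pi-\theta_1$. Moving the contour to the right, or to the left, gives
$$I(t)=-\sum_{j\ge0}\Delta_j(-t)^j\quad(0<t<e^{-\varepsilon}),\qquad I(t)=\sum_{j<0}\Delta_j(-t)^j\quad(t>e^{\varepsilon}).$$
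By (23) and analytic continuation, the second identity holds for all $t>e^{-0.35\chi}$.

The Laurent series $\sum_{j\in\mathbb Z}\Delta_j(-t)^j$ converges in the nonempty annulus $e^{-0.35\chi}<|t|<e^{-\varepsilon}$, and it vanishes for positive $t$ there. So every $\Delta_j$ is zero. We have proved
$$\partial_\sigma(A\circ\varphi_{\hat x,j})(u)=\partial_\sigma(A\circ\varphi_{\hat x,j})(0)\qquad(u\in E,\ j\in\mathbb Z).\tag{24}$$

### Step 6. Rescaling and the maximum principle

Choose $j\to+\infty$ along a sequence with $\hat f^j\hat x\in\mathcal K$, $\hat f^j\hat x\to\hat x$, and $\sigma'=\sigma\operatorname{sgn}d_j$ constant. Fix $i\ge0$. By (9) and (24) at index $j+i$, the function
$$\partial_{\sigma'}(A\circ f^i\circ\varphi_{\hat f^j\hat x})$$
takes the same value on $d_jE$ as at $0$.

Now $|d_j|\to\infty$, and $0$ is a density point of $E$. So every real number is a limit of points of $d_jE$. Passing to the limit, we find that $\partial_{\sigma'}G$ is constant on $\mathbb R$, where $G=A\circ f^i\circ\varphi_{\hat x}$.

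Let $J_l$ be the interval containing $x_0$ in its interior. We check that $\varphi_{\hat x}(\mathbb R)=J_l$. Take $k\to\infty$ with $\hat f^{-k}\hat x\in\mathcal K$ and $\hat f^{-k}\hat x\to\hat x$.

* For fixed $u$ and large $k$, we have $x_{-k}+d_{-k}u\in J_l$ and $f^k(J_l)=J_l$. Hence $\varphi_{\hat x}(u)\in J_l$.
* We have $\varphi_{\hat x}(\mathbb R)=f^k\big(\varphi_{\hat f^{-k}\hat x}(\mathbb R)\big)\supset f^k\big(B(x_{-k},r_*/2)\big)$. By exactness, this contains $J_l$ for large $k$.

It follows that $G$ attains its maximum and its minimum. At a maximum $\partial_{\sigma'}G\le0$, and at a minimum $\partial_{\sigma'}G\ge0$. So the constant is $0$.

By the definition of $\partial_{\sigma'}$, the function $G$ then equals its maximum on a half-line in the direction $\sigma'$. It also equals its minimum on such a half-line. These half-lines intersect, so $G$ is constant.

Thus $A$ is constant on $f^i(J_l)$ for every $i$, which means $A'\equiv0$ on $J$. ∎

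## 9. Proof of Corollary D

(a) If the critical orbit is finite, apply Theorem A. Otherwise, note that $X(v_k)\ne0$ for some $k$, so $U_c\not\equiv0$. By Theorem B,
$$\Sigma_c=\frac{\Psi-\Psi_0-H_c}{\rho_cU_c}$$
in an annulus whose outer boundary is $|\lambda|=e^{-\chi_c/2}$. The functions $\Psi_0$, $H_c$ and $U_c$ are holomorphic near this circle. So a meromorphic continuation of $\Psi$ across an arc would give one of $\Sigma_c$. Apply Theorem C(i).

(b) Avila and Moreira proved that almost every quadratic map without an attracting cycle is Collet–Eckmann [AM1]. They also proved that, for almost every such map, the critical point lies in the basin of $\mu$, and the Lyapunov exponent of the critical value exists and equals $\int\log|f'|\,d\mu$ [AM2, Theorem B and Corollary 1.1 of the arXiv version].

For a Collet–Eckmann quadratic map, all cycles repel, and $J=\operatorname{supp}\mu$ is an exact cycle of intervals containing the critical point (see [MS]). So $f|_J$ is Lyapunov regular and $c$ is typical.

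In particular $(v_k)$ is dense in $J$, so $X\not\equiv0$ on $J$ implies $U_c\not\equiv0$. Argue as in (a), using Theorem C(ii). ∎
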